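\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newenvironment{code}[1]{\medskip\noindent#1
\begin{enumerate}[label=\arabic*,nosep,leftmargin=2.5em]}{\end{enumerate}\medskip}

\title{Nonmonotone Isaacs problems, arbitrary control sets,\\ and subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Implicit schemes for stochastic control problems and games lead to nonlinear systems in which each of $M$ states applies a \emph{Hamiltonian} to a list of linear \emph{stencils}. Efficient solvers for these systems rely on extra structure, usually monotone or diagonally dominant matrices. We assume only that the stencils make the system uniquely solvable for every increasing Hamiltonian. The Hamiltonians may be nonconvex, may come from infinite control sets, and are accessed only through their signs. For stencil data of polynomial size, we give a randomized algorithm that reaches accuracy $\epsilon$ after $2^{\widetilde O(\sqrt M)}\log(1/\epsilon)$ expected evaluations, with a comparable amount of arithmetic. Finite min-max problems, with any pattern of alternation and polynomially many controls per state, are solved exactly in expected time $2^{\widetilde O(\sqrt M)}$. The proof combines (i) an antisymmetry between the paths obtained by freezing two different controls and (ii) a reweighting procedure that replaces a general Hamiltonian by Boolean ones.
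\end{abstract}

\noindent\textbf{AMS subject classifications.} 65H10, 65N22, 68W20, 90C33, 93E20

\section{Introduction}

We study the algebraic systems that must be solved at each timestep of an implicit scheme for a Hamilton-Jacobi-Bellman or Isaacs equation, or for the quasi-variational inequalities of impulse control. These systems have the following form.

\begin{problem}
For each state $i\in\{1,\dots,M\}$, let $\cA_i$ be a finite nonempty set of integer row vectors of length $M$ (the stencils) and let $H_i\colon\R^{\cA_i}\to\R$ be nondecreasing (the Hamiltonian). Writing $A_iv:=(av)_{a\in\cA_i}$, find $v\in\R^M$ such that
\begin{equation}\label{eq:problem}
H_i(A_iv)=0\quad\text{for all }i.
\end{equation}
\end{problem}

The main instance is the Isaacs problem
\begin{equation}\label{eq:isaacs}
\inf_{w\in W_i}\sup_{z\in Z_i}\Big\{\sum_{a\in\cA_i}\gamma_{ia}(w,z)\,av-b_i(w,z)\Big\}=0\quad\text{for all }i,
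\end{equation}
where $\gamma_{ia}\ge0$ and the control sets $W_i,Z_i$ are arbitrary. A Bellman problem is the case in which each $Z_i$ is a single point. If the stencils are $v_i$ and the differences $v_i-v_j$, then \eqref{eq:problem} is a degenerate elliptic scheme in the sense of \cite{Ob}. We allow general stencils, such as those of high order differences.

Azimzadeh and Forsyth \cite{AF} analyze Bellman problems whose policy matrices are monotone, and obtain monotonicity from weakly chained diagonal dominance. Under that hypothesis the problem is well posed, and policy iteration terminates after at most as many steps as there are policies. Well-posedness needs much less. It is enough that the determinants of the policy matrices share a sign, which is the row $\mathcal W$-property of \cite{SG}. Policy iteration can then cycle (Example \ref{ex:cycle}). This raises the question of what well-posedness alone gives computationally.

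Strictly diagonally dominant problems are contractions in the maximum norm. For those, a quasi-polynomial algorithm is given in \cite{SF}, and \cite{Fe} explains a recent polynomial algorithm due to OpenAI. Under the determinant condition alone, \eqref{eq:problem} contains the linear complementarity problem with a P-matrix (P-LCP), in which each state has two controls. The published worst-case bounds that we know for it are exponential, for instance $O(1.4143^M)$ in \cite{FGMS} (see also \cite{SW}). Interior point bounds depend polynomially on the handicap of the matrix, which can be exponentially large \cite{MVV}. For Bellman problems with more controls, \cite{GMR,GMRS} give bounds that are linear in the number of controls but at least exponential in $M$.

Problem \eqref{eq:problem} is considerably more general than the P-LCP. A finite min-max problem can be rewritten with two choices per equation \cite{BFG}, but this introduces an unknown for every control. A bound that is subexponential in the order of the resulting LCP therefore need not be subexponential in $M$. A general Hamiltonian admits no finite rewriting at all. It can be treated by nested bisection, at the cost of the $M$-th power of the number of digits.

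Our main findings are as follows. Here $m$ is the total number of stencils and $U$ bounds their entries.
\begin{itemize}
\item Every problem \eqref{eq:problem} satisfying the determinant condition is solved to accuracy $\epsilon$ with
\[
(2m\log_22U)^{O(\sqrt{M\log 2m})}\cdot\log(2R/\epsilon)
\]
expected evaluations of the signs of the $H_i$, where $R$ bounds the size of the data (Theorem \ref{thm:main}). No convexity, smoothness, or finiteness of control sets is assumed.
\item If each equation is a min-max expression in at most $N$ affine functions, the solution is found exactly, and the exponent is $O(\sqrt{M\log N})$ (Theorem \ref{thm:selection}). It does not depend on the size or depth of the expression.
\end{itemize}

Several ingredients are borrowed. Freezing a random control and recursing is the idea behind the subexponential algorithms of Kalai \cite{Ka} and Matou\v sek, Sharir, and Welzl \cite{MSW}, and enlarging a set of active constraints one at a time also appears in \cite{Ka}. Their analyses use an objective function, which \eqref{eq:problem} lacks. We use Lemma \ref{lem:anti} in its place. That lemma concerns paths of the kind followed in principal pivoting \cite{CD}, and it is a continuous relative of the fact that two coordinates of a unique sink orientation cannot influence each other at the same vertex \cite{SW,GGL}. The doubling of weights in \S\ref{sec:general} is modelled on Clarkson's algorithm \cite{Cl}.

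The paper is arranged as follows. \S\ref{sec:wp} characterizes well-posedness and states the main theorem. \S\ref{sec:sel} solves min-max problems exactly. \S\ref{sec:general} reduces general Hamiltonians to that case, and \S\ref{sec:ex} gives examples. Two arithmetic lemmas are proved in the appendices.

\section{Well-posedness}\label{sec:wp}

Throughout, $\|\cdot\|$ is the maximum norm, $e$ is a vector of ones, and $e_s$ is a standard basis vector. Let $m:=\sum_i|\cA_i|$ and let $U\ge1$ be an integer bounding the absolute values of the stencil entries. Set
\[
\Delta:=(MU)^M\quad\text{and}\quad\Gamma:=M\Delta .
\]
Then $\Delta$ bounds every minor of every matrix whose rows are stencils. A \emph{policy matrix} is a square matrix whose $i$-th row belongs to $\cA_i$ for each $i$. Our assumptions are:
\begin{enumerate}[label=(H\arabic*)]
\item The determinants of the policy matrices are nonzero and have the same sign.
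\item Each $H_i$ is continuous and nondecreasing, and $H_i(\xi)<H_i(\xi')$ whenever $\xi_a<\xi'_a$ for all $a$.
\item A rational $R>0$ is given such that $H_i(-Re)\le0\le H_i(Re)$ for all $i$.
\end{enumerate}
For \eqref{eq:isaacs}, (H2) and (H3) hold if $\gamma$ and $b$ are bounded, $\sum_a\gamma_{ia}\ge c>0$, and $R\ge\sup|b|/c$.

\begin{lem}\label{lem:witness}
Suppose (H1). For each $u\ne0$ there is a state $i$, called a \emph{witness} for $u$, such that the numbers $au$ with $a\in\cA_i$ all have the same sign and satisfy $|au|\ge\|u\|/\Gamma$.
\end{lem}
\begin{proof}
Otherwise we can pick a row from the convex hull of each $\cA_i$ so that the resulting matrix $A$ satisfies $\|Au\|<\|u\|/\Gamma$. By multilinearity, $\det A$ is a convex combination of nonzero integers of the same sign, so $|\det A|\ge1$. Likewise, the cofactors of $A$ are at most $\Delta$ in absolute value. Hence $\|u\|\le M\Delta\|Au\|<\|u\|$, a contradiction.
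\end{proof}

\begin{defn}
A map $G\colon\R^M\to\R^M$ is \emph{admissible} if, for all $x,y$ and all $i$,
\[
\min_{a\in\cA_i}a(x-y)\le G_i(x)-G_i(y)\le\max_{a\in\cA_i}a(x-y).
\]
\end{defn}

In particular, if $i$ is a witness for $x-y$, then $G_i(x)-G_i(y)$ is nonzero and has the same sign as every $a(x-y)$ with $a\in\cA_i$.

\begin{lem}\label{lem:bij}
Suppose (H1). An admissible map $G$ is a bijection, and
\begin{equation}\label{eq:lip}
\|x-y\|/\Gamma\le\|G(x)-G(y)\|\le MU\|x-y\|.
\end{equation}
\end{lem}
\begin{proof}
The upper bound is immediate and the lower bound follows from Lemma \ref{lem:witness}. The range of $G$ is closed by \eqref{eq:lip} and open by invariance of domain, so it is $\R^M$.
\end{proof}

Under (H2) and (H3), there is a unique number $F_i(x)$ such that
\begin{equation}\label{eq:F}
H_i\big(A_ix-F_i(x)e\big)=0.
\end{equation}
If $a(x-y)\le c$ for all $a\in\cA_i$, then $H_i(A_ix-(F_i(y)+c)e)\le0$, and so $F_i(x)\le F_i(y)+c$. Thus $F$ is admissible. Moreover, $\|F(0)\|\le R$, and \eqref{eq:problem} is equivalent to $F(v)=0$.

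\begin{prop}\label{prop:wp}
Problem \eqref{eq:problem} has a unique solution for all Hamiltonians satisfying (H2) and (H3) if and only if (H1) holds. In that case $\|v\|\le\Gamma R$.
\end{prop}
\begin{proof}
Under (H1), apply Lemma \ref{lem:bij} to $F$. If (H1) fails, then by continuity some matrix with rows in the convex hulls of the $\cA_i$ is singular. Its convex coefficients define linear Hamiltonians for which the solution is not unique.
\end{proof}

For finite Bellman problems, this characterization is in \cite{SG}. The next example, which uses a matrix from \cite{StW}, shows that well-posedness does not make policy iteration converge.

\begin{example}[Failure of policy iteration]\label{ex:cycle}\upshape
Consider $\min(v_i,\ v_i+2v_{i+1}-1)=0$ for $i=1,2,3$, with indices modulo $3$. Each policy matrix has determinant $1$ or $9$, and the solution is $e/3$. Policy iteration started at $(-1,1,0)$ produces $(0,-1,1)$, then $(1,0,-1)$, and then returns to $(-1,1,0)$.
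\end{example}

An \emph{evaluation} is a request for the sign of some $H_i$ at a rational point. We can now state the main result.

\begin{thm}\label{thm:main}
Suppose (H1)--(H3), let $0<\epsilon\le R$ be rational, and set $X:=2m\log_22U$. There is a randomized algorithm that terminates almost surely and returns $x$ with $\|x-v\|\le\epsilon$, where $v$ solves \eqref{eq:problem}. The expected number of evaluations is at most
\[
X^{O(\sqrt{M\log 2m})}\cdot\log(2R/\epsilon).
\]
The expected number of bit operations is at most $X^{O(\sqrt{M\log2m})}$ times a polynomial in the encoding lengths of $R$ and $\epsilon$. All implied constants are absolute.
\end{thm}

If $m$ and $\log U$ are polynomial in $M$, the first factor is $\exp(O(\sqrt M\log^{3/2}M))$.

\section{Selection problems}\label{sec:sel}

We assume (H1) from now on.

\begin{defn}
In a \emph{selection problem}, each state $i$ has a set $\Lambda_i$ of $n_i\ge1$ controls. These sets are disjoint. A control $q\in\Lambda_i$ has a stencil $a_q\in\cA_i$, an offset $\theta_q\in\Z$, and a residual $r_q(x):=a_qx-\theta_q$. State $i$ also has a \emph{rule} $f_i\colon2^{\Lambda_i}\to\{0,1\}$ that is nondecreasing under inclusion, with $f_i(\emptyset)=0$ and $f_i(\Lambda_i)=1$. The task is to solve $G(x)=0$, where
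\[
G_i(x):=\max_{S:\,f_i(S)=1}\ \min_{q\in S}r_q(x).
\]
\end{defn}

Every expression built from the $r_q$ with $\min$ and $\max$ has this form. The rules are accessed only by queries. The map $G$ is admissible, so the solution is unique. Directly from the definition,
\begin{equation}\label{eq:sign}
G_i(x)=t\iff f_i(\{q\in\Lambda_i:r_q(x)>t\})=0\ \text{ and }\ f_i(\{q\in\Lambda_i:r_q(x)\ge t\})=1.
\end{equation}
Thus $G_i(x)$ equals one of the residuals and can be computed with $n_i$ queries. A \emph{policy} $\pi$ picks one control at each state. We write $A_\pi$ and $\theta_\pi$ for its matrix and vector of offsets. The solution equals $A_\pi^{-1}\theta_\pi$ for some policy $\pi$.

\begin{thm}\label{thm:selection}
Let $N\ge2$ bound the $n_i$, and set $Y:=MN\log_22U$. A selection problem can be solved exactly by a randomized algorithm using $Y^{O(\sqrt{M\log N})}$ expected queries and bit operations, together with a number of bit operations polynomial in $Y$ and the encoding length of the offsets.
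\end{thm}

The rest of this section proves Theorem \ref{thm:selection}.

\subsection{Paths}

For a state $s$ and $t\in\R$, let $x_s(t):=G^{-1}(te_s)$. Each of these paths passes through the solution at $t=0$. If $t>t'$, the only possible witness for $x_s(t)-x_s(t')$ is $s$. It follows that
\begin{equation}\label{eq:incr}
t\mapsto r_p(x_s(t))\text{ is strictly increasing for every }p\in\Lambda_s.
\end{equation}

To \emph{freeze} state $s$ at $p\in\Lambda_s$ is to replace $G_s$ by $r_p$. This gives another selection problem. Let $y_p$ be its solution and let $t_p:=G_s(y_p)$, so that $y_p=x_s(t_p)$.

\begin{defn}
Let $p\in\Lambda_s$ and $q\in\Lambda_i$ with $i\ne s$. We say $p$ \emph{reaches} $q$ if $t_p\ne0$ and $r_q(x_s(t))=0$ for some $t$ with $0<t/t_p\le1$.
\end{defn}

If $p$ does not reach $q$, the residual of $q$ does not change sign on the way from $y_p$ to the solution, so $q$ can be ignored there. The following lemma shows that this happens often.

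\begin{lem}[Antisymmetry]\label{lem:anti}
If $p$ reaches $q$, then $q$ does not reach $p$.
\end{lem}
\begin{proof}
Let $p\in\Lambda_s$ and $q\in\Lambda_i$, and suppose that each reaches the other. There are points $y=x_s(t)$ and $y'=x_i(t')$ with
\[
r_q(y)=0,\qquad r_p(y')=0,\qquad 0<t/t_p\le1,\qquad 0<t'/t_q\le1.
\]
Since $G(y)-G(y')=te_s-t'e_i$, we have $y\ne y'$, and a witness for $y-y'$ must be $s$ or $i$. By symmetry, suppose it is $s$. Then $a_p(y-y')=r_p(y)$ is nonzero and has the sign of $t$. However, $r_p(x_s(t_p))=0$ and $t$ lies between $0$ and $t_p$, so \eqref{eq:incr} gives $t\,r_p(y)\le0$. This is a contradiction.
\end{proof}

Let $\cS:=\{i:n_i\ge2\}$ and $d:=|\cS|$. Fix an integer $K\ge1$. We call $p\in\Lambda_s$, where $s\in\cS$, \emph{bad} if
\[
\zeta(p):=\sum_{i\in\cS\setminus\{s\}}\frac{|\{q\in\Lambda_i:p\text{ does not reach }q\}|}{n_i}<K.
\]

\begin{lem}\label{lem:bad}
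Draw $s$ uniformly from $\cS$ and then $p$ uniformly from $\Lambda_s$. The probability that $p$ is bad is at most $(2K+1)/d$.
\end{lem}
\begin{proof}
Give each $p\in\Lambda_s$ the weight $\omega_p:=1/n_s$. Let $\beta_s\le1$ be the total weight of the bad controls at $s$, and let $\beta:=\sum_{s\in\cS}\beta_s$. The probability in question is $\beta/d$. By Lemma \ref{lem:anti}, of any two bad controls at different states, at least one fails to reach the other. Hence
\[
K\beta\ge\sum_{p\text{ bad}}\omega_p\zeta(p)\ge\frac12\Big(\beta^2-\sum_s\beta_s^2\Big)\ge\frac{\beta^2-\beta}2,
\]
and so $\beta\le2K+1$.
\end{proof}

\subsection{The algorithm}

The algorithm freezes a random control, solves the frozen problem, and tries to pass from there to the solution. The same $K$ is used in all recursive calls.

\begin{code}{\textsc{Select}(a selection problem)}
\item \textbf{if} $d\le4K+2$, test all policies using \eqref{eq:sign} and \textbf{return} the solution
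\item \textbf{repeat}
\item \quad draw $s$ uniformly from $\cS$ and $p$ uniformly from $\Lambda_s$
\item \quad $y\gets$ \textsc{Select}(the problem with $s$ frozen at $p$)
\item \quad \textbf{if} $G_s(y)=0$, \textbf{return} $y$
\item \quad \textbf{if} \textsc{Traverse}$(s,y)$ returns a point, \textbf{return} that point
\end{code}

The path from $y=y_p$ to the solution may have exponentially many pieces, so \textsc{Traverse} does not follow it. It maintains sets $E_i\subset\Lambda_i$ of controls known to matter, and fixes the signs of all other controls at their values at $y$. We always have $E_s=\Lambda_s$. For $i\ne s$, the set $E_i$ contains every $q\in\Lambda_i$ with $r_q(y)=0$. Write $E:=\bigcup_iE_i$. The \emph{reduced problem} has control sets $E_i$ and rules
\[
f_i^E(S):=f_i\big(S\cup\{q\in\Lambda_i\setminus E_i:r_q(y)>0\}\big).
\]
By \eqref{eq:sign} at $y$, we have $f_i^E(\emptyset)=0$ and $f_i^E(E_i)=1$, so this is a selection problem. Denote its map by $G^E$ and let
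\[
z(t):=(G^E)^{-1}(te_s).
\]
Again by \eqref{eq:sign}, $z(t_p)=y$. We say $z(t)$ is \emph{consistent} if $r_q(z(t))\,r_q(y)\ge0$ for all $q\notin E$.

\begin{lem}\label{lem:cons}
If $z(t)$ is consistent, then $z(t)=x_s(t)$.
\end{lem}
\begin{proof}
The equation at $s$ is the same in both problems. Let $i\ne s$ and $T:=\{q\in\Lambda_i\setminus E_i:r_q(y)>0\}$. Among the controls in $\Lambda_i\setminus E_i$, those with positive residual at $z(t)$ belong to $T$, and those in $T$ have nonnegative residual at $z(t)$. Since $f_i$ is nondecreasing, the two conditions in \eqref{eq:sign} for $G_i^E(z(t))=0$ imply the two conditions for $G_i(z(t))=0$.
\end{proof}

Let $D:=8\Delta^2$ and $\mathcal T:=\{t_p\}\cup\{t\in D^{-1}\Z:0\le t/t_p<1\}$. For $t\in D^{-1}\Z$, the vector $Dz(t)$ solves the reduced problem with the integer offsets $D(\theta_q+t)$ at state $s$ and $D\theta_q$ elsewhere. It is therefore computed by one call to \textsc{Select}.

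\begin{code}{\textsc{Traverse}$(s,y)$}
\item $E_s\gets\Lambda_s$, and $E_i\gets\{q\in\Lambda_i:r_q(y)=0\}$ for $i\ne s$
\item \textbf{while} $\sum_{i\in\cS\setminus\{s\}}(1-|E_i|/n_i)\ge K$
\item \quad \textbf{if} $z(0)$ is consistent, \textbf{return} $z(0)$
\item \quad by bisection, find adjacent $t^-,t^+\in\mathcal T$ with $|t^-|<|t^+|$
\item[] \qquad such that $z(t^-)$ is inconsistent and $z(t^+)$ is consistent
\item \quad add to $E$ one control $q\notin E$ with $r_q(z(t^-))\,r_q(y)<0$
\item \textbf{return} failure
\end{code}

Consistency need not be monotone in $t$. The bisection starts from the endpoints $0$ and $t_p$, and simply keeps an inconsistent inner endpoint and a consistent outer one.

\begin{lem}\label{lem:reach}
The control added on line 5 of \textsc{Traverse} is reached by $p$.
\end{lem}

The proof is in Appendix \ref{app:reach}. The controls placed in $E_i$ for $i\neq s$ on line 1 are reached by $p$ at $t=t_p$. Hence the sum on line 2 is always at least $\zeta(p)$. Each pass through the loop either returns or enlarges $E$, so
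\begin{equation}\label{eq:succ}
\textsc{Traverse}\text{ can fail only if }p\text{ is bad.}
\end{equation}
By Lemma \ref{lem:cons}, any point that it returns is the solution.

\subsection{Running time}

The size of the offsets is controlled by the following lemma, proved in Appendix \ref{app:ft}.

\begin{lem}\label{lem:ft}
In time polynomial in $Y$ and the encoding length of the offsets, a selection problem can be reduced to one with the same stencils and rules whose offsets have $Y^{O(1)}$ bits.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:selection}]
Apply Lemma \ref{lem:ft} and run \textsc{Select} with $K:=\lceil\sqrt{M\ln N}\,\rceil$. For any problem arising in the recursion, let
\[
\varphi:=\sum_i\ln n_i\le M\ln N.
\]
The call on line 4 of \textsc{Select} decreases $d$ by one and does not increase $\varphi$. A call made by \textsc{Traverse} does not increase $d$. It decreases $\varphi$ by at least $K$, because of the condition on line 2 and the inequality $-\ln u\ge1-u$. Every recursive call has fewer controls than its parent.

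We first bound the numbers involved. Let $\Theta\ge1$ bound the offsets of a problem. By Cramer's rule, $|r_q(y_p)|\le(M\Delta+1)\Theta$ for every $q$, and the same bound holds for $|t_p|$. The offsets passed on by \textsc{Traverse} are therefore at most $D(M\Delta+2)\Theta$. At most $M\ln N$ such calls are nested, so all offsets have $Y^{O(1)}$ bits. Consequently, there are bounds $Q,W=Y^{O(1)}$, valid throughout the recursion, such that:
\begin{itemize}
\item one run of \textsc{Traverse} makes at most $Q$ calls to \textsc{Select};
\item one pass through lines 3--6 of \textsc{Select} costs at most $W$, excluding recursive calls;
\item line 1 of \textsc{Select} costs at most $C:=WN^{4K+2}$.
\end{itemize}
Here cost counts both queries and bit operations. A query to a reduced rule is one query to the original rule.

Let $J:=4M(Q+1)$ and $\rho_d:=(2K+1)/d$. Define $c_d:=1$ for $d\le4K+2$ and
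\[
c_d:=\frac{c_{d-1}}{1-\rho_d-1/(4M)}\quad\text{for }4K+2<d\le M.
\]
We claim that the expected cost of \textsc{Select} is at most $Cc_dJ^{j}$, where $j:=\lfloor\varphi/K\rfloor$. We use induction on the total number of controls. The claim is clear if $d\le4K+2$. Otherwise $\varphi\ge d\ln2>K$, so $j\ge1$. The expected cost of one pass through lines 3--6 is then at most
\[
W+Cc_{d-1}J^j+QCc_dJ^{j-1}\le CJ^j\Big(c_{d-1}+\frac{c_d}{4M}\Big)=(1-\rho_d)\,Cc_dJ^j.
\]
The passes are independent and identically distributed. By \eqref{eq:succ} and Lemma \ref{lem:bad}, each succeeds with probability at least $1-\rho_d$. Wald's identity now gives the claim.

Finally, $\rho_d+1/(4M)\le3/4$ for $d>4K+2$, and $(1-u)^{-1}\le\exp(2u)$ for $0\le u\le3/4$. Hence $c_M\le2M^{4K+2}$. The expected cost is at most
\[
2W(MN)^{4K+2}J^{(M\ln N)/K}=Y^{O(\sqrt{M\log N})}.\qedhere
\]
\end{proof}

\section{General Hamiltonians}\label{sec:general}

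If each quantity $av$ is rounded down to a finite set of thresholds, the sign of $H_i$ becomes a monotone Boolean function, and we obtain a selection problem. A uniform set of thresholds fine enough for accuracy $\epsilon$ would put $\log(1/\epsilon)$ in the exponent. We instead use $O(m)$ thresholds per stencil and move them adaptively. The solution of the rounded problem may be far from $v$, but we show that it is right about the location of $av$ for at least one stencil $a$. This is enough for a reweighting argument.

\subsection{The rounded problem}

Let
\[
\eta:=\frac{\epsilon}{MU\Gamma^2},\qquad B:=\Big\lceil\frac{MU\Gamma R}{\eta}\Big\rceil+1,\qquad\hat v:=v/\eta.
\]
By Proposition \ref{prop:wp}, $|a\hat v|<B$ for every stencil $a$.

For each of the $m$ pairs $(i,a)$ with $a\in\cA_i$, we maintain a positive probability vector $\mu_{ia}$ on $I:=\{-B+1,\dots,B\}$. It determines a partition of $I$ into intervals, called \emph{blocks}, as follows. For $k=1,\dots,4m$, the least point at which the cumulative mass is at least $k/(4m)$ is a block by itself. The remaining maximal intervals are the other blocks. There are at most $8m$ blocks, and
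\begin{equation}\label{eq:light}
\text{every block with more than one point has mass at most }1/(4m).
\end{equation}
The \emph{thresholds} of $(i,a)$ are the right endpoints of its blocks. They include $B$.

In the \emph{rounded problem}, the controls at state $i$ are the pairs $(a,\theta)$ with $a\in\cA_i$ and $\theta$ a threshold of $(i,a)$. The residual of $(a,\theta)$ is $ax-\theta$. For a set $S$ of such controls, let
\[
\xi(S)_a:=\max\big(\{-B\}\cup\{\theta:(a,\theta)\in S\}\big),\qquad
f_i(S):=\begin{cases}1&\text{if }H_i(\eta\,\xi(S))\ge0,\\0&\text{otherwise.}\end{cases}
\]
This rule is nondecreasing. Since $|a\hat v|<B$, (H2) gives $H_i(-\eta Be)<0<H_i(\eta Be)$. The rounded problem is therefore a selection problem. It has at most $8m^2$ controls per state, and one query costs one evaluation.

\begin{code}{\textsc{Reweight}$(\epsilon)$}
\item let every $\mu_{ia}$ be uniform on $I$
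\item \textbf{repeat}
\item \quad compute the solution $\hat x$ of the rounded problem by Theorem \ref{thm:selection}
\item \quad \textbf{if} $\|F(\eta\hat x)\|\le\epsilon/\Gamma$, \textbf{return} $\eta\hat x$
\item \quad \textbf{for} each $(i,a)$ such that $\lceil a\hat x\rceil$ lies in a block with more than one point
\item \qquad double $\mu_{ia}$ on that block and renormalize
\end{code}

By \eqref{eq:F}, $|F_i(x)|\le c$ if and only if $H_i(A_ix-ce)\le0\le H_i(A_ix+ce)$. Thus line 4 takes $2M$ evaluations. By \eqref{eq:lip}, a returned point is within $\epsilon$ of $v$.

\subsection{Convergence}

\begin{lem}\label{lem:hit}
If the test on line 4 fails, then for some pair $(i,a)$, the integers $\lceil a\hat x\rceil$ and $\lceil a\hat v\rceil$ lie in the same block, and this block has more than one point.
\end{lem}
\begin{proof}
By \eqref{eq:lip}, $\|\eta\hat x-v\|>\epsilon/(MU\Gamma)$, that is, $\|\hat x-\hat v\|>\Gamma$. Let $i$ be a witness for $\hat x-\hat v$. The numbers $a(\hat x-\hat v)$ with $a\in\cA_i$ have the same sign and exceed $1$ in absolute value.

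Let $S^0$ and $S^+$ be the sets of controls at $i$ whose residuals at $\hat x$ are nonnegative and positive, respectively. By \eqref{eq:sign},
\[
H_i(\eta\,\xi(S^+))<0=H_i(\eta A_i\hat v)\le H_i(\eta\,\xi(S^0)).
\]
Suppose $a\hat x<a\hat v$ for all $a\in\cA_i$. Then $\xi(S^0)_a\le\max(-B,a\hat x)<a\hat v$ for all $a$, and the last inequality contradicts (H2). Hence $a\hat v<a\hat x-1$ for all $a\in\cA_i$.

The first inequality and the monotonicity of $H_i$ give some $a\in\cA_i$ with $\theta^-:=\xi(S^+)_a<a\hat v$. The number $\theta^-$ is either $-B$ or a threshold, and it is less than $B$. Let $\theta^+$ be the least threshold above it. Since $(a,\theta^+)\notin S^+$, we have $a\hat x\le\theta^+$. Therefore
\[
\theta^-<a\hat v<a\hat x-1<a\hat x\le\theta^+,
\]
and the block $\{\theta^-+1,\dots,\theta^+\}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
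Consider the quantity
\[
\Psi:=\sum_{(i,a)}\ln\mu_{ia}(\lceil a\hat v\rceil)\le0,
\]
which initially equals $-m\ln2B$. Suppose the test on line 4 fails. By Lemma \ref{lem:hit}, the doubling on line 6 adds $\ln2$ to at least one term. By \eqref{eq:light}, renormalizing subtracts at most $\ln(1+1/(4m))\le1/(4m)$ from each term. Hence $\Psi$ increases by at least $\ln2-1/4>2/5$. The number of rounds is therefore at most
\[
1+\tfrac52m\ln2B\le X^{O(1)}\log(2R/\epsilon).
\]

Each round applies Theorem \ref{thm:selection} with $N=8m^2$, for which $Y\le X^3$. The vectors $\mu_{ia}$ need not be stored entry by entry. Before normalization, each is piecewise constant with values that are powers of two, and a round adds at most two breakpoints. The blocks can thus be computed in time polynomial in $m$ and $\log B$. The stated bounds follow.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Finite games}

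Consider the problem
\[
\min_{w\in W_i}\max_{z\in Z_i}\big\{a_i(w,z)v-b_i(w,z)\big\}=0\quad\text{for all }i,
\]
with integer data and $|W_i||Z_i|\le N$. It is a selection problem in which $f_i(S)=1$ if and only if, for every $w$, there is a $z$ with $(w,z)\in S$. Assumption (H1) says that the matrices of all pairs of pure policies have determinants of one sign. Theorem \ref{thm:selection} then solves the game exactly in expected time $2^{\widetilde O(\sqrt M)}$ when $N$ and the encoding length are polynomial in $M$. The same holds for any number of alternations.

Taking each $Z_i$ to be a single point gives the finite Bellman problem, and in particular the generalized P-LCP. For the P-LCP itself, $N=2$ and the bound is $(2M\log_22U)^{O(\sqrt M)}$.

\subsection{Discretized control problems}

Suppose every policy matrix $A$ is weakly chained diagonally dominant and has a positive diagonal part $A^0$. The off-diagonal entries may have either sign. The matrix $A^0+t(A-A^0)$ is strictly diagonally dominant for $0\le t<1$, and it is nonsingular at $t=1$ by \cite[Lemma 3.2]{AF}. Hence $\det A>0$ and (H1) holds. This covers the penalized and modified direct control schemes of \cite{AF}.

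Diagonal dominance is not needed. Let $L$ be a rational matrix with $L+L^{\intercal}$ negative semidefinite, such as a fourth order periodic discretization of the Laplacian. A timestep of a game with controlled volatility and stopping reads
\[
\min\Big(v_i-g_i,\ \inf_{w\in W_i}\sup_{z\in Z_i}\big\{v_i-\sigma_i(w,z)(Lv)_i-b_i(w,z)\big\}\Big)=0,
\]
where $b$ is bounded and $0\le\sigma_i\le\bar\sigma$ for a rational $\bar\sigma>0$. Take as stencils the $i$-th rows of the identity and of the identity minus $\bar\sigma L$, scaled to be integral. The latter matrix has positive principal minors, so (H1) holds on every grid. The volatility may degenerate and the control sets may be infinite.

In general, Theorem \ref{thm:main} bounds the total running time whenever the sign of $H_i$ can be computed in polynomial time. This includes (i) circuits built from minima, maxima, and positive linear combinations, (ii) values of matrix games, which arise when the players move simultaneously, and (iii) scalar controls in an interval with linear effect and quadratic cost.

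\subsection{Order statistics}

The rule $f_i(S)=1$ if and only if $|S|\ge\alpha_i$ makes $G_i$ the $\alpha_i$-th largest residual. Let $P_1,\dots,P_M\subset\Z^{M-1}\times\Z$ be nonempty sets of at most $N$ points. Suppose that no hyperplane of $\R^{M-1}$ meets the convex hulls of all $M$ projected sets. Assign to $(p',p_M)\in P_i$ the stencil $(p',1)$ and the offset $p_M$. The separation hypothesis gives (H1).

For $1\le\alpha_i\le|P_i|$, the solution describes a hyperplane that has fewer than $\alpha_i$ points of $P_i$ strictly below it and at least $\alpha_i$ points on or below it, for every $i$. This is the $\alpha$-Ham-Sandwich cut of \cite{SZ}, under a separation hypothesis stronger than theirs (compare \cite{BFG}). Theorem \ref{thm:selection} finds it in expected time $Y^{O(\sqrt{M\log N})}$.

\section{Concluding remarks}

The determinant condition (H1) is exactly what is needed for \eqref{eq:problem} to be well posed for all Hamiltonians. We have shown that it also suffices to solve the problem in expected time subexponential in the number of states. The number of evaluations is linear in the number of digits, and nothing is required of the control sets beyond a way to evaluate signs.

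The result is a worst-case guarantee, and we do not propose the algorithm as a replacement for policy iteration on monotone schemes. It assumes that the stencils are known and that signs are evaluated exactly, and it does not verify (H1). We do not know whether the randomness can be removed, or whether the exponent $1/2$ can be lowered. A polynomial algorithm for \eqref{eq:problem} would in particular solve the P-LCP in polynomial time.

\appendix

\section{Proof of Lemma \ref{lem:reach}}\label{app:reach}

\begin{proof}
Suppose $t_p>0$. The other case is the same with the direction of $t$ reversed. For a policy $\pi$ of the reduced problem and any control $q\in\Lambda_i$, define
\[
x_\pi(t):=A_\pi^{-1}(\theta_\pi+te_s),\qquad
g_{\pi q}(t):=\begin{cases}r_q(x_\pi(t))&\text{if }i\ne s,\\ r_q(x_\pi(t))-t&\text{if }i=s.\end{cases}
\]
By Cramer's rule, $(\det A_\pi)\,g_{\pi q}(t)=\alpha+\beta t$ for integers $\alpha,\beta$ with $|\beta|\le2\Delta$. Call $t$ \emph{critical} if it is the zero of such a function with $\beta\ne0$. There are finitely many critical values, and distinct ones differ by at least $1/(4\Delta^2)>1/D$. Hence $[t^-,t^+]$ contains at most one.

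Let $O$ be an interval containing no critical value, and pick $t_1\in O$. Then $z(t_1)=x_\pi(t_1)$ for some $\pi$. By \eqref{eq:sign}, whether $G^E(x_\pi(t))=te_s$ depends only on the signs of the $g_{\pi q}(t)$, and these are constant on $O$. Therefore $z=x_\pi$ on $O$, and consistency does not vary on $O$. Since $z$ is continuous by \eqref{eq:lip}, we also have $z=x_\pi$ on the closure of $O$.

Now let $q$ be the control added on line 5. The function $r_q(z(t))\,r_q(y)$ is negative at $t^-$ and nonnegative at $t^+$. Let $t^*$ be its least zero in $(t^-,t^+]$. Immediately to the left of $t^*$, the function $r_q(z(t))$ is nonzero and agrees with some $g_{\pi q}$. Hence $t^*$ is critical, and $(t^*,t^+]$ contains no critical value.

As $z(t^+)$ is consistent, so is $z(t)$ for all $t\in(t^*,t^+]$. By continuity, $z(t^*)$ is consistent (this is immediate if $t^*=t^+$). Lemma \ref{lem:cons} gives $z(t^*)=x_s(t^*)$. Thus $r_q(x_s(t^*))=0$ with $0<t^*\le t_p$, so $p$ reaches $q$.
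\end{proof}

\section{Proof of Lemma \ref{lem:ft}}\label{app:ft}

We use the following theorem of Frank and Tardos \cite{FT}. Given $\theta\in\mathbb{Q}^k$ and a positive integer $C$, one can compute in polynomial time a vector $\bar\theta\in\Z^k$ with $\|\bar\theta\|\le2^{4k^3}C^{k(k+2)}$ such that $c\theta$ and $c\bar\theta$ have the same sign for every integer row vector $c$ with $\|c\|_1<C$.

\begin{proof}
Apply this theorem to the vector of all offsets, with $k\le MN$ and $C:=(M+1)\Delta+1$. The entries of $\bar\theta$ have $Y^{O(1)}$ bits. For each policy $\pi$ and control $q$, Cramer's rule shows that
\[
(\det A_\pi)\big(a_qA_\pi^{-1}\theta_\pi-\theta_q\big)=c\theta,
\]
where $c$ is an integer vector that does not depend on $\theta$ and satisfies $\|c\|_1<C$. By \eqref{eq:sign}, $A_\pi^{-1}\theta_\pi$ solves the original problem if and only if $A_\pi^{-1}\bar\theta_\pi$ solves the problem with offsets $\bar\theta$. Given the solution of the latter, pick a control with zero residual at each state to form $\pi$, and return $A_\pi^{-1}\theta_\pi$.
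\end{proof}

\end{document}
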